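# Moduli spaces of parabolic bundles are globally F-regular in every characteristic

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the moduli space of semistable parabolic bundles with fixed determinant on a smooth projective curve in characteristic $p>0$ is globally $F$-regular. There is no restriction on $p$, the curve, the marked points, the rank or the weights. This proves the conjecture of Mehta and Ramadas in the stronger form proposed by Sun and Zhou.

## 1. Introduction

Let $k$ be an algebraically closed field of characteristic $p>0$. Let $C$ be a smooth connected projective curve over $k$ of genus $g\ge0$, let $L$ be a line bundle on $C$, and let $r\ge 2$. A parabolic datum $\omega$ is a finite, possibly empty, set of points of $C$ with a flag type and rational weights at each point.

Write $\mathcal U^L_{C,\omega}$ for the moduli space of $\omega$-semistable parabolic bundles of rank $r$ and determinant $L$. As in [SZ1], it is the GIT quotient of the fixed-determinant parameter scheme. It is also the scheme-theoretic fibre of the determinant map, even when $p\mid r$ (Remark 7.3).

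A normal variety $Z$ is *globally $F$-regular* if, for every effective divisor $D$, the map $\mathcal O_Z\to F^e_*\mathcal O_Z(D)$ splits for some $e>0$ [Sm].

### Previous results

- Mehta and Ramadas [MR] proved Frobenius splitting in rank two for a **generic** curve and $p\ge5$. They conjectured it for every curve when the determinant is fixed.
- Sun and Zhou [SZ1] proved that in characteristic zero $\mathcal U^L_{C,\omega}$ is of globally $F$-regular **type**. This concerns an unspecified dense set of reductions. They conjectured global $F$-regularity for every curve in characteristic $p$ and every rank.
- Sun and Zhou [SZ2] later proved Frobenius splitting in any rank for a **generic** curve with **generic** marked points and $p>3r$.
- In characteristic zero, Moon and Yoo [MY] proved that these spaces are of Fano type. Wang–Wen [WW] and Zhang–Zhou [ZZ] treated other classical groups.

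To my knowledge, both conjectures have remained open.

### New results

**Theorem A.** *For all $p$, $C$, $r$, $L$ and $\omega$, the variety $\mathcal U^L_{C,\omega}$ is globally $F$-regular whenever it is nonempty.*

Consequently it is Frobenius split and Cohen–Macaulay, and its nef line bundles have no higher cohomology [Sm]. Theorem A implies [SZ1, Theorem 1.1] by spreading out [SZ1, Lemma 2.9]. The generalized parabolic sheaves also studied in [SZ1] are not treated here.

On the way we prove a vanishing theorem known in characteristic zero by work of Teleman [Te]. Dominant line bundles are defined in §2.1.

**Theorem B.** *For all $p$ and $C$, every dominant line bundle on the stack of rank $r$ bundles with determinant $L$ and full flags at finitely many points has no higher cohomology.*

This gives the Verlinde formula for every smooth curve in every characteristic (Remark 7.4).

### Method and credits

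We use descending induction on powers of Frobenius, following Deligne–Illusie [DI], Hara [Ha] and Mehta–Srinivas [MSr]. For this to work for every $p$, we need vanishing theorems for polyvector fields.

We prove such theorems on the moduli stack, using symmetric powers of $C$ and Demazure's $\mathbb P^1$-fibration argument [Dem] (§§3–4). They pass to semistable loci only in low degrees. That range grows when marked points are added, a device taken from [SZ1]. The main additional step is that sections of $K^{1-p}$ and its twists lift when a general point is added (§6). This makes the low-degree information sufficient.

We also use a theorem of Ishizuka and Yoshikawa [IY], which builds on Petrov [Pe]. A short proof is included as Lemma 5.1.

## 2. Stacks of parabolic bundles

### 2.1. Line bundles

Let $I,J\subset C(k)$ be disjoint finite sets, with a chosen point $x_0\in I$. Let $X_{I,J}$ be the stack of rank $r$ bundles $E$ equipped with

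- an isomorphism $\det E\cong L$;
- a full flag in $E|_x$ for each $x\in I$;
- a line in $E|_y$ for each $y\in J$.

Put $X_I=X_{I,\emptyset}$. These stacks are smooth and irreducible. For $I'\supset I\cup J$, the map $X_{I'}\to X_{I,J}$ is a tower of projective bundles. Pullback along it therefore preserves the cohomology of vector bundles.

A full flag at $x$ is the same as an increasing chain of bundles $(E_{x,j})_{j\in\mathbb Z}$ with $E_{x,0}=E$, with $E_{x,j+r}=E_{x,j}(x)$, and with successive quotients of length one. The quotients $\xi_{x,j}=E_{x,j}/E_{x,j-1}$ define line bundles on the stack. We suppress constant one-dimensional factors. Then $\xi_{x,j}$ depends only on $j$ modulo $r$, and $\xi_{x,1}$ is the line of the flag.

A *weight $a$ of level $\ell\geq 0$* assigns to each $x\in I\cup J$ a sequence of integers with $a_{x,j+r}=a_{x,j}+\ell$. For $y\in J$ we require $a_{y,2}=\dots=a_{y,r}$. The weight defines a line bundle on $X_{I,J}$:
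$$\mathcal O(a)=\det R\Gamma(C,E)^{-\ell}\otimes\bigotimes_x\bigotimes_{j=1}^r\xi_{x,j}^{\,a_{x,j}}.$$
The numbers $a_{x,j+1}-a_{x,j}$ are its *gaps*.

We call $a$ and $\mathcal O(a)$ *dominant* if all gaps are nonnegative. Pullback to $X_{I'}$ preserves dominance. We call $a$ *positive* if all gaps not forced to vanish are positive. In that case $\varepsilon(a)$ denotes the smallest nonzero gap divided by $\ell$.

The anticanonical bundle $\kappa$ of $X_I$ has level $2r$ and all gaps equal to $2$ ([Su, Proposition 2.2], [SZ2, Lemma 2.11]). The anticanonical bundle of $X_{I,J}$ is $\kappa\otimes\bigotimes_{y\in J}\xi_{y,1}^{-r}$.

For $x\in I$, let $\rho_{x,j}$ be the morphism that forgets the $E_{x,i}$ with $i\equiv j \pmod r$. This also makes sense for $j\equiv0$, because the determinant of any one member of the chain determines the others. The morphism $\rho_{x,j}$ is the $\mathbb P^1$-bundle of lines in $E_{x,j+1}/E_{x,j-1}$. On its fibres, $\xi_{x,j}$ has degree $-1$ and $\xi_{x,j+1}$ has degree $1$. The bundle $\det R\Gamma(C,E)^{-1}$ has degree $1$ if $j\equiv 0$, and degree $0$ otherwise. Thus in all cases
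$$\deg\big(\mathcal O(a)|_{\text{fibre of }\rho_{x,j}}\big)=a_{x,j+1}-a_{x,j}.$$

Fix a parameter $t$ and a trivialization of $L$ at $x$. The formal trivializations of the chain that respect the determinant form a torsor under the Iwahori subgroup $\mathrm{Iw}\subset SL_r(k[[t]])$. So every finite-dimensional algebraic representation of $\mathrm{Iw}$ gives a vector bundle on the stack. Since $\mathrm{Iw}$ is connected and pro-solvable, this bundle is filtered by the line bundles $\bigotimes_j\xi_{x,j}^{e_j}$, where $e$ runs through the torus weights of the representation.

We write $(V_\ell)$ for the following statement.

> $(V_\ell)$: $H^m(X_{I,J},B)=0$ for all $m>0$, all $I,J$, and all dominant $B$ of level $\ell$.

It suffices to check this for $J=\emptyset$. Theorem B says that $(V_\ell)$ holds for all $\ell$.

### 2.2. Semistable loci

Let $a$ be a positive weight on $X=X_{I,J}$. For a subbundle $E'\subset E$, let $S_x\subset\{1,\dots,r\}$ be the set of jumps of the flag induced on $E'|_x$. At points of $J$, first refine the line to any full flag. Define
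$$\operatorname{pardeg}E'=\deg E'-\frac1\ell\sum_x\sum_{j\in S_x}a_{x,j}.$$
This gives the usual parabolic semistability.

We use the standard GIT construction, which is valid in every characteristic ([MSe], [SZ2, §2]). The semistable locus $X^{ss}$ is a quasi-compact open substack. It has a projective GIT quotient $M$, which is an adequate moduli space in the sense of [Al]. A positive power of $\mathcal O(a)$ descends to an ample line bundle on $M$.

The next lemma is a form of [Su, Proposition 5.1].

**Lemma 2.1.** *The complement of $X^{ss}$ has codimension at least $\varepsilon(a)(|I|+|J|)-r^2$.*

*Proof.* Consider pairs $E'\subset E$ with fixed numerical invariants. Let $E'$ and $E''=E/E'$ have ranks $r',r''$ and degrees $d',d''$. The stack of such pairs is representable over $X$. It is smooth of dimension $\dim X+\chi$, where $\chi$ is the Euler characteristic of the sheaf of flag-preserving maps $E'\to E''$.

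Riemann–Roch gives
$$-\chi=r'r''(g-1)+r''d'-r'd''+\sum_x\#\{(i,j): i\in S_x,\ j\notin S_x,\ a_{x,i}<a_{x,j}\}.$$
If $E'$ destabilizes $E$, then
$$r''d'-r'd''>\sum_x\ \sum_{i\in S_x,\ j\notin S_x}\frac{a_{x,i}-a_{x,j}}\ell.$$
After substitution, each pair $(i,j)$ with unequal weights contributes at least $\varepsilon(a)$, and the other pairs contribute zero. Every marked point has a pair with unequal weights. $\square$

Let $\widetilde X\to X$ be the torsor of trivializations of $\xi_{x_0,1},\dots,\xi_{x_0,r-1}$. Its group $T$ is the diagonal torus of $SL_r$. Let $U(a)\subset\widetilde X$ be the preimage of $X^{ss}$.

Let $\mathfrak g$ be the vector bundle on $C\times X$ of traceless endomorphisms of $E$ that preserve all flags and lines and act by zero on every $\xi_{x_0,j}$. The tangent complex of $\widetilde X$ is $R\Gamma(C,\mathfrak g)[1]$.

The next lemma refines the observation in [SZ2] that one full flag makes the stabilizers of polystable objects linearly reductive.

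**Lemma 2.2.** *The stack $U=U(a)$ is a smooth scheme. The map $f:U\to M$ is affine, and $(f_*\mathcal O_U)^T=\mathcal O_M$.*

*Proof.* Let $\phi$ be a flag-preserving endomorphism of a semistable $E$ that acts by zero on all $\xi_{x_0,j}$. Suppose $\phi\ne0$. Put $Q=E/\ker\phi$, and let $S$ be the saturation of the image.

Choose local bases of $Q$ and $S$ adapted to the induced flags at $x$. An entry of $Q\to S$ from weight $a_{x,i}$ to weight $a_{x,j}$ vanishes to order at least $(a_{x,j}-a_{x,i})/\ell$. This inequality is strict at $x_0$. Taking determinants gives $\operatorname{pardeg}S>\operatorname{pardeg}Q$, which contradicts semistability.

So $\phi=0$. The automorphism groups of points of $U$ therefore have no nontrivial $k$-points and have zero Lie algebra. Hence $U$ is a smooth algebraic space.

The map $U\to X^{ss}$ is affine and $X^{ss}\to M$ is adequately affine. A quasi-compact, quasi-separated, adequately affine morphism of algebraic spaces is affine [Al, Theorem 4.3.1]. So $f$ is affine. The last assertion holds because $X^{ss}=[U/T]$. $\square$

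Taking $T$-invariants is exact. Serre vanishing on $M$ therefore gives, for every $T$-equivariant coherent sheaf $\mathcal G$ on $U(a)$,
$$H^m\big(U(a),\mathcal G\otimes\mathcal O(a)^q\big)^T=0\qquad(m>0,\ q\gg0).\tag{2.1}$$

We also use the following standard consequence of the vanishing of local cohomology.

> **(Depth)** On a smooth stack, let $\mathcal P$ be a bounded complex of vector bundles in degrees $\ge -N$. Removing a closed substack of codimension at least $c$ does not change $H^m(\mathcal P)$ for $m\le c-N-2$.

**Lemma 2.3.** *Let $P$ be a smooth variety and $\mathcal V$ a vector bundle on $P\times X$. Then $R^m=R^m\mathrm{pr}_{P*}\mathcal V$ is coherent, and:*

1. *If $H^m(X,\mathcal V_s)=0$ at a closed point $s$, then $R^m$ vanishes near $s$.*
2. *If in addition $P$ is a curve, then $H^m(X,\mathcal V_y)=0$ for all but finitely many $y$.*

*Proof.* Pull back to $X_{I'}$ with $I'$ large. By Lemma 2.1 and (Depth), in any fixed range of degrees we may restrict to the $\kappa$-semistable locus. Coherence then follows from Lemma 2.2 and the projectivity of $M$.

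For a local parameter $t$ at $s$, the module $R^m/tR^m$ injects into the corresponding direct image over the divisor $t=0$. Induction on $\dim P$ and Nakayama's lemma give (1).

On a curve, $H^m(X,\mathcal V_y)$ is an extension of $\operatorname{Tor}_1(R^{m+1},k(y))$ by $R^m\otimes k(y)$. This gives (2). $\square$

**Lemma 2.4.** *$(V_0)$ holds.*

*Proof.* A dominant line bundle of level zero is trivial. Fix $m>0$ and enlarge $I$. Choose a positive weight $a$ with $\varepsilon(a)\ge1/(2r)$ for which semistability equals stability. This is possible because the flags are full: perturb the normalized weight of $\kappa$ away from finitely many hyperplanes.

For large $I$ we have $H^m(X_I,\mathcal O)=H^m(M,\mathcal O_M)$. Stable objects have automorphism group $\mu_r$. Hence $U=U(a)\to M$ is a torsor under the split torus $T/\mu_r$, and $M$ is smooth.

We recall the classical argument that $M$ is stably rational. Choose $n$ so that all $E(nx_0)$ occurring on $U$ are globally generated, of positive degree, and have $H^1=0$. Consider the vector bundle over $U$ with fibre $H^0(E(nx_0))^{r-1}$. The tuples that are independent at every point of $C$ form a dense open subset, since dependence at a given point has codimension two. Such a tuple is the same as an extension
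$$0\to\mathcal O_C^{r-1}\to E(nx_0)\to L(rnx_0)\to0 .$$
These extensions have no automorphisms. So our open set is also open in a $T$-torsor over a flag bundle over the affine space of extensions. It is therefore rational.

The groups $H^m(\mathcal O)$ are birational invariants of smooth projective varieties in every characteristic [CR]. Applying this to a rational product $M\times\mathbb P^d$ gives $H^m(M,\mathcal O_M)=0$. $\square$

## 3. Non-dominant weights

For $n\in\mathbb Z$, let $f(n)$ be the distance from $n$ to $\{0,1\}$. For a weight $a$ of level $\ell$ on $X_I$, put
$$\delta(a)=\min_b\ \sum_{x\in I}\sum_{j=1}^r f(a_{x,j}-b_{x,j}),$$
where $b$ runs over the dominant weights of level $\ell$.

**Lemma 3.1.** *Assume $(V_\ell)$. Then $H^m(X_I,\mathcal O(a))=0$ for $m>\delta(a)$.*

*Proof.* We use induction on $\delta(a)$. If $a$ is dominant, the assertion follows from $(V_\ell)$. Otherwise fix a point $x$ at which $a$ has a negative gap, and omit $x$ from the notation. Choose a minimizing $b$ and put $e=a-b$.

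We claim that for some $j$,
$$b_j=b_{j+1},\qquad e_j\ge1,\qquad e_{j+1}\le0.\tag{3.1}$$
Suppose not. Define $b^+$ by raising $b_j$ by one wherever $e_j\ge1$. Define $b^-$ by lowering $b_j$ by one wherever $e_j\le0$. Both are dominant, because (3.1) never holds. Minimality compared with $b^+$ excludes $e_j\ge2$, and minimality compared with $b^-$ excludes $e_j\le-1$. Hence $a=b^+$ at $x$, a contradiction.

Take $j$ as in (3.1), and put $n=e_j-e_{j+1}\ge1$. Then $\mathcal O(a)$ has degree $-n$ on the fibres of $\rho=\rho_{x,j}$. If $n=1$, all its cohomology vanishes.

If $n\ge2$, then
$$H^m(X_I,\mathcal O(a))=H^{m-1}\big(X_I,\rho^*R^1\rho_*\mathcal O(a)\big).$$
Put $V=E_{j+1}/E_{j-1}$. We have $R^1\rho_*\xi_j^n=(\operatorname{Sym}^{n-2}V^\vee)^\vee\otimes\det V$. Therefore $\rho^*R^1\rho_*\mathcal O(a)$ is filtered by line bundles $\mathcal O(a^{(s)})$ for $0<s<n$. Here $a^{(s)}$ is obtained by replacing $(a_j,a_{j+1})$ periodically with $(a_j-s,a_{j+1}+s)$.

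The function $f$ is convex. It is not affine on $[e_{j+1},e_j]$, because this interval strictly contains $[0,1]$. Hence
$$f(e_j-s)+f(e_{j+1}+s)<f(e_j)+f(e_{j+1}).$$
So $\delta(a^{(s)})\le\delta(a)-1$, and the induction hypothesis applies. $\square$

A *root* is an $r$-periodic sequence with one entry $1$, one entry $-1$, and zeros elsewhere in each period. If $e$ is a sum of at most $n$ roots, where $n\ge1$, then
$$\sum_{j=1}^r f(e_j)\le 2n-1.\tag{3.2}$$
Indeed $\sum_j|e_j|\le2n$, and $e$ either vanishes or has a positive entry.

## 4. Polyvector fields

Let $\sigma:C^i\to C^{(i)}$ be the quotient by the symmetric group $\mathfrak S_i$. For a vector bundle $\mathcal V$ on $C\times P$, put
$$\Gamma^i\mathcal V=(\sigma_*\mathcal V^{\boxtimes i})^{\mathfrak S_i}.$$
Locally $\mathcal V$ is trivial. Then $\Gamma^i\mathcal V$ is a direct sum of direct images of structure sheaves under the finite flat maps $\prod_sC^{(i_s)}\to C^{(i)}$. So $\Gamma^i\mathcal V$ is a vector bundle on $C^{(i)}\times P$, compatible with base change in $P$. In particular it is defined when $P$ is a stack.

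The following is a case of Deligne's symmetric Künneth formula [De].

**Lemma 4.1.** *Let $P$ be a variety, and suppose that $H^0(C,\mathcal V_s)=0$ for all $s\in P$. Then there is a natural isomorphism*
$$R\,\mathrm{pr}_{P*}\Gamma^i\mathcal V\cong\big(\wedge^iR^1\mathrm{pr}_{P*}\mathcal V\big)[-i].$$

*Proof.* The inclusion $\Gamma^i\mathcal V\subset\sigma_*\mathcal V^{\boxtimes i}$ gives a map
$$R^i\mathrm{pr}_{P*}\Gamma^i\mathcal V\to(R^1\mathrm{pr}_{P*}\mathcal V)^{\otimes i}.$$
Embed the exterior power in the target by antisymmetrization. We show that the map is an isomorphism onto it, and that the other direct images vanish. By base change, we may take $P$ to be a point.

Pushing forward along a finite map $C\to\mathbb P^1$ reduces the assertion to $C=\mathbb P^1$. There $\mathcal V=\bigoplus_s\mathcal O(-d_s)$ with all $d_s\ge1$. The bundle $\Gamma^i\mathcal V$ is the sum of the direct images of $\boxtimes_s\Gamma^{i_s}\mathcal O(-d_s)$ over all $\sum i_s=i$. The exterior power has the corresponding decomposition. So we may assume $\mathcal V=\mathcal O(-d)$.

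Now $\Gamma^i\mathcal V=\mathcal O_{\mathbb P^i}(-d)$, whose cohomology is concentrated in degree $i$. The Serre dual of our map is the trace
$$H^0(\mathbb P^1,\mathcal O(d-2))^{\otimes i}\to H^0(\mathbb P^i,\mathcal O(d-i-1)).$$
It antisymmetrizes a polynomial and divides by the Vandermonde determinant. Schur polynomials form an integral basis of the symmetric polynomials. So in every characteristic this trace identifies its target with $\wedge^iH^0(\mathcal O(d-2))$. $\square$

**Proposition 4.2.** *Assume $(V_\ell)$. Let $B$ be dominant of level $\ell$ on $X=X_{I,J}$, and let $i\ge1$. Then*
$$H^n\big(C^{(i)}\times X,\ \Gamma^i\mathfrak g\otimes B\big)=0\qquad\text{for }n>2i.$$
*If all gaps of $B$ at $x_0$ are at least $2$, this also holds for $n=2i$.*

*Proof.* Let $D=\sum n_xx\in C^{(i)}$ have $s(D)$ distinct points. Pull back to $X_{I'}$, where $I'=I\cup J\cup\operatorname{supp}D$.

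Near $x$, the bundle $\mathfrak g$ is associated with an $\mathrm{Iw}$-stable lattice in $\mathfrak{sl}_r(k((t)))$. Hence $(\Gamma^i\mathfrak g)|_D$ is associated with a finite-dimensional representation of the product of the Iwahori groups at the points of $D$. Its torus weights at $x$ are sums of at most $n_x$ roots. Lemma 3.1 and (3.2) give
$$H^m\big(X,(\Gamma^i\mathfrak g)|_D\otimes B\big)=0\quad\text{for }m>\sum_{x\in\operatorname{supp}D}(2n_x-1)=2i-s(D).\tag{4.1}$$

Let $R^m$ be the $m$-th direct image of $\Gamma^i\mathfrak g\otimes B$ on $C^{(i)}$. By Lemma 2.3, it is supported on $\{D:s(D)\le2i-m\}$. This set has dimension at most $2i-m$. The Leray spectral sequence proves the first assertion.

Now suppose that the gaps at $x_0$ are at least $2$. Adding one root at $x_0$ keeps $B$ dominant. If $x_0$ occurs in $D$, we may therefore absorb one root into $B$. The contribution of $x_0$ is then at most $2n_{x_0}-2$, and the bound in (4.1) improves by one.

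Suppose that $\operatorname{supp}R^m$ had a component of dimension $s=2i-m$. Then $s\ge1$, and the component would be the whole image of a map
$$C^s\to C^{(i)},\qquad (y_\nu)\mapsto\sum n_\nu y_\nu,\qquad n_\nu\ge1.$$
This image contains a divisor through $x_0$ with exactly $s$ distinct points, contradicting the improved bound. So every nonzero $R^m$ has support of dimension less than $2i-m$. This proves the second assertion. $\square$

Write $\mathcal T$ for the tangent bundle. Lemma 4.1, Proposition 4.2 and (Depth) give the following.

**Corollary 4.3.** *Assume $(V_\ell)$, and let $B$ be dominant of level $\ell$. Let $W=U(a')\subset\widetilde X_{I,J}$ have complement of codimension at least $2N+3$. Then for $1\le i\le N$:*

1. $H^{i+1}(W,\wedge^i\mathcal T\otimes B)^T=0$;
2. $H^{i}(W,\wedge^i\mathcal T\otimes B)^T=0$ *if all gaps of $B$ at $x_0$ are at least $2$.*

## 5. The de Rham complex and Theorem B

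Let $Z$ be a smooth variety with canonical bundle $K_Z$ and relative Frobenius $F:Z\to Z'$. Put
$$\mathcal S_Z=\mathcal Hom(F_*\Omega_Z^\bullet,\mathcal O_{Z'}).$$
We suppress Frobenius twists from now on. If $T$ acts on $Z$, it acts on $Z'$ through its own Frobenius map. The complexes and canonical maps below are then $T$-equivariant. Twisting affects neither the vanishing of invariants nor (2.1).

The complex $\mathcal S_Z$ lies in degrees $[-\dim Z,0]$. Duality for $F$ and the Cartier isomorphism [BK, §1.3] give
$$\mathcal S_Z^{-i}=F_*(\wedge^i\mathcal T\otimes K_Z^{1-p}),\qquad\mathcal H^{-i}(\mathcal S_Z)=\wedge^i\mathcal T.$$
The augmentation $\operatorname{Tr}:\mathcal S_Z\to\mathcal O_Z$ is evaluation at $1$, that is, the Frobenius trace.

**Lemma 5.1** ([IY, Theorem A]). *If $1\in H^0(Z,\mathcal O)$ lifts to $H^0(Z,\mathcal S_Z)$, then $\mathcal S_Z\simeq\bigoplus_i\wedge^i\mathcal T[i]$.*

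*Proof.* Put $\mathcal P=F_*\mathcal O_Z$. Let $\mathcal D$ be the Frobenius direct image of the ring of crystalline differential operators. It is locally free over its central subalgebra $\mathcal Z=\operatorname{Sym}\mathcal T_{Z'}$, and $\mathcal D\otimes_{\mathcal Z}\mathcal O_{Z'}=\mathcal End(\mathcal P)$ [BMR, §§1.3, 2.2]. The Spencer resolution gives $\mathcal S_Z\simeq\mathcal P^\vee\otimes^{\mathbf L}_{\mathcal D}\mathcal P$.

Let $\mathcal D'$ be the tensor product over $\mathcal Z$ of $\mathcal D$ with the Koszul dg algebra resolving $\mathcal O_{Z'}$. Then $\mathcal D'\simeq\mathcal End(\mathcal P)$. Let $\mathcal A=\bigoplus_i\wedge^i\mathcal T[i]$, with zero differential. Since $\mathcal T_{Z'}\subset\mathcal Z$ kills $\mathcal P^\vee$, we have $\mathcal P^\vee\otimes_{\mathcal D}\mathcal D'=\mathcal A\otimes\mathcal P^\vee$. Hence
$$\mathcal S_Z\simeq(\mathcal A\otimes\mathcal P^\vee)\otimes^{\mathbf L}_{\mathcal D'}\mathcal P$$
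is a dg $\mathcal A$-module.

Filter by exterior degree. By Morita equivalence, $\mathcal P^\vee\otimes^{\mathbf L}_{\mathcal D'}\mathcal P\simeq\mathcal O_{Z'}$. So the associated graded module is $\mathcal A$, and the multiplication maps $\wedge^i\mathcal T\otimes\mathcal H^0(\mathcal S_Z)\to\mathcal H^{-i}(\mathcal S_Z)$ are isomorphisms. Acting on a lift of $1$ now gives a quasi-isomorphism $\mathcal A\to\mathcal S_Z$. $\square$

### A comparison map

Fix a nonempty $U=U(a)\subset\widetilde X_I$, and put $N=\dim U$. Let $J$ be any finite set disjoint from $I$ with
$$|J|\ge r(2N+3+r^2).\tag{5.1}$$
On $X_{I,J}$, take the weight $a'$ of level $2r$ with gaps $2$ at the points of $I$ and nonzero gaps $r$ at the points of $J$. By Lemma 2.1, $W=U(a')$ has complement of codimension at least $2N+3$.

Let $\pi:\widetilde X_{I,J}\to\widetilde X_I$ be the projection, and put $Y=\pi^{-1}(U)$. This is a tower of projective bundles over $U$. The dual of pullback of differential forms is a map $\mathcal S_Y\to\pi^*\mathcal S_U$. Its target lies in degrees $\ge-N$, so it factors through the canonical truncation $\tau^{\ge-N}\mathcal S_Y$.

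For a line bundle $B$ on $X_I$, we obtain a map
$$\theta:H^0(W,\tau^{\ge-N}\mathcal S_W\otimes B)\longrightarrow H^0(W\cap Y,\pi^*\mathcal S_U\otimes B)=H^0(U,\mathcal S_U\otimes B).\tag{5.2}$$
The equality follows from (Depth) and $R\pi_*\mathcal O_Y=\mathcal O_U$. The map $\theta$ is $T$-equivariant and commutes with $\operatorname{Tr}$.

**Proposition 5.2.** *For every positive weight $a$ on $X_I$, the complex $\mathcal S_{U(a)}$ is isomorphic to the direct sum of its shifted cohomology sheaves.*

*Proof.* The obstructions to lifting $1$ to $H^0(W,\tau^{\ge-N}\mathcal S_W)^T$ lie in the groups $H^{i+1}(W,\wedge^i\mathcal T)^T$ for $1\le i\le N$. These vanish by Lemma 2.4 and Corollary 4.3(1). Apply $\theta$ to a lift, and then apply Lemma 5.1. $\square$

For a line bundle $B$ on $X_I$, put $B^+=\kappa^{p-1}\otimes B^p$. The terms and the cohomology sheaves of $\mathcal S_U\otimes B$ give two spectral sequences:
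$$H^m(U,\wedge^i\mathcal T\otimes B^+)^T\ \Longrightarrow\ H^{m-i}(U,\mathcal S_U\otimes B)^T,\tag{5.3}$$
$$H^m(U,\wedge^i\mathcal T\otimes B)^T\ \Longrightarrow\ H^{m-i}(U,\mathcal S_U\otimes B)^T.\tag{5.4}$$
By Proposition 5.2, the second degenerates before taking invariants, and hence also afterwards.

**Proof of Theorem B.** Let $B$ be dominant and fix $m_0>0$. On any enlargement of $I$, the bundle $A=B\otimes\kappa$ has positive weight with $\varepsilon\ge2/(\ell+2r)$. Let $U$ be the scheme associated with this weight. For $I$ large,
$$H^{m_0}(X_I,B)=H^{m_0}(U,B)^T.$$

For a power $q$ of $p$, consider the assertion
$$H^m(U,\wedge^i\mathcal T\otimes\kappa^{-1}\otimes A^q)^T=0\qquad\text{for all }m>i\geq 0.$$
It holds for large $q$ by (2.1). We have $(\kappa^{-1}\otimes A^q)^+=\kappa^{-1}\otimes A^{pq}$. So (5.3) and the degeneration of (5.4) show that the assertion for $pq$ implies the assertion for $q$. The case $q=1$, $i=0$ gives $H^{m_0}(U,B)^T=0$. $\square$

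## 6. Lifting sections when a point is added

Let $V$ be a vector space with coordinates $z_1,\dots,z_r$. Taking the coefficient of $(z_1\cdots z_r)^{p-1}$ defines an $SL(V)$-invariant map
$$\gamma:\operatorname{Sym}^{r(p-1)}V^\vee\to k.$$
This is the Frobenius trace on $H^0(K^{1-p})$ of the projective space of lines in $V$. For a projective bundle it gives the trace along the fibres.

**Proposition 6.1.** *Let $B=\mathcal O(b)$ be dominant on $X=X_{I,J}$, with all gaps at $x_0$ at least $p-1$. For all but finitely many $y\in C$, the map*
$$\gamma:H^0\big(X,\operatorname{Sym}^{r(p-1)}(E|_y)^\vee\otimes B\big)\to H^0(X,B)$$
*is surjective.*

*Proof.* The kernels of $\gamma$ form a vector bundle $\mathcal K$ on $C\times X$. We will modify it along $\{x_0\}\times X$ to a vector bundle $\mathcal K'$ with
$$H^1(X,\mathcal K'_{x_0}\otimes B)=0.\tag{6.1}$$
Lemma 2.3(2) then gives $H^1(X,\mathcal K_y\otimes B)=0$ for general $y$, which proves the proposition. The proof of (6.1) is a filtered, cyclic version of the cancellation argument for Pieri's rule.

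*Step 1: the modification.* Work at $x_0$ and omit it from the notation. Put $\lambda_j=b_{j+1}-b_j\ge p-1$.

In the standard chain, $E_j$ is spanned by vectors $v_i$ with $i\le j$, where $v_{i-r}=tv_i$. The dual coordinates satisfy $z_{j+r}=tz_j$. An element of $\mathrm{Iw}$ sends $z_j$ to a nonzero multiple of $z_j$ plus a convergent combination of the $z_i$ with $i>j$.

Every monomial $t^cz_1^{u_1}\cdots z_r^{u_r}$ with $c\in\mathbb Z$ and $\sum u_j=r(p-1)$ can be written uniquely as
$$z^{[n]}=(z_1\cdots z_r)^{p-1}\prod_{j=1}^r\Big(\frac{z_{j+1}}{z_j}\Big)^{n_j}.$$
Here $n$ is an $r$-periodic sequence of integers with
$$u_j=p-1+n_{j-1}-n_j\ge0 .$$
Multiplication by $t$ adds $1$ to every $n_j$. The kernel of $\gamma$ is spanned by the monomials with nonconstant $n$. The group $\mathrm{Iw}$ sends $z^{[n]}$ to a combination of monomials $z^{[n']}$ with $n'\ge n$ componentwise.

The monomials with nonconstant $n\ge0$ therefore span an $\mathrm{Iw}$-stable lattice in $\ker\gamma$. This lattice defines $\mathcal K'$. The fibre $\mathcal K'_{x_0}$ is associated with the representation whose basis is indexed by the finite set
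$$\Sigma=\{n:\ \min_jn_j=0,\ \ n\ne0,\ \ u_j\ge0\text{ for all }j\}.$$
The torus weight of $z^{[n]}$ gives the line bundle $\bigotimes_j\xi_j^{-u_j}$. After tensoring with $B$, its gaps are
$$\lambda_j+u_j-u_{j+1}.\tag{6.2}$$

*Step 2: a partition of $\Sigma$.* Put $m_j=n_j+b_j-(p-1)j$. Then
$$m_{j+1}-m_j=\lambda_j-u_{j+1},\qquad m_{j+r}-m_j=\ell-r(p-1)\ge0.$$
Define
$$\bar m_j=\min_{i\ge j}m_i,\qquad R=\{j:m_j=\bar m_j\}.$$
The set $R$ is nonempty and periodic. For each proper nonempty periodic subset $R\subset\mathbb Z$, fix an index $j(R)\notin R$ with $j(R)+1\in R$.

Partition $\Sigma$ into classes as follows.

- If $R=\mathbb Z$, the class of $n$ is $\{n\}$.
- Otherwise put $j=j(R)$. The class of $n$ consists of the elements with the same $\bar m$, the same $R$, and the same $n_i$ for all $i\not\equiv j$.

In the second case, the class is obtained by varying $n_j$ subject to exactly the conditions
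$$u_j\ge0,\qquad u_{j+1}\ge\lambda_j+1.\tag{6.3}$$
Indeed, the second inequality says that $m_j>m_{j+1}$, which is forced by $j\notin R$ and $j+1\in R$. Conversely, varying $m_j$ periodically while keeping $m_j>m_{j+1}$ changes neither $\bar m$ nor $R$. Since $\lambda_j\ge p-1$, the same inequality forces $n_j>n_{j+1}$. So the conditions $\min n=0$ and $n\neq0$ are also preserved.

*Step 3: the filtration.* Suppose $n\le n'$. Then $\bar m\le\bar m'$. If $\bar m=\bar m'$, then $R'\subset R$. Consider the triple
$$\Big(\sum_{i=1}^r\bar m_i,\quad-|R\cap[1,r]|,\quad\sum_{1\le i\le r,\ i\not\equiv j(R)}n_i\Big),$$
with last entry $0$ if $R=\mathbb Z$. It is constant on classes. It increases strictly in lexicographic order when $n\le n'$ lie in different classes.

Our representation therefore has an $\mathrm{Iw}$-stable filtration in which each quotient is spanned by one class.

*Step 4: the quotients.* If $R=\mathbb Z$, then $m$ is nondecreasing, so $u_{j+1}\le\lambda_j$ for all $j$. By (6.2), the corresponding line bundle tensored with $B$ is dominant. It has no higher cohomology by Theorem B.

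Otherwise, by (6.3), the quotient has a basis
$$w\,z_{j+1}^{\lambda_j+1}\,z_j^{\alpha}z_{j+1}^{\beta},\qquad\alpha,\beta\geq 0,\quad \alpha+\beta=d.$$
Here $d$ is fixed, and $w$ is a fixed monomial in $t^{\pm1}$ and the other coordinates. The only off-diagonal terms of the $\mathrm{Iw}$-action that survive in this quotient raise $n_j$ alone. They come from replacing $z_j$ by $z_{j+1}$.

The associated bundle, tensored with $B$, is therefore
$$\rho_{x_0,j}^*\operatorname{Sym}^d(E_{j+1}/E_{j-1})^\vee\otimes\mathcal N,$$
where $\mathcal N$ is a line bundle of degree $\lambda_j-(\lambda_j+1)=-1$ on the fibres of $\rho_{x_0,j}$. All its cohomology vanishes. This proves (6.1). $\square$

## 7. Proof of Theorem A

Choose $I$ containing the marked points of $\omega$, and so large that the $\kappa$-unstable locus in $X_I$ has codimension at least two. Let $U\subset\widetilde X_I$ be the scheme associated with $\kappa$, and let $N=\dim U$. Put
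$$B_e=\kappa^{p^e-1},\qquad\text{so that}\qquad B_0=\mathcal O,\quad B_e^+=B_{e+1}.$$
A section $s$ of $B_{e+1}$ is a section of the degree-zero term of $\mathcal S_U\otimes B_e$. It therefore has a class $[s]\in H^0(U,\mathcal S_U\otimes B_e)$.

**Lemma 7.1.** *Let $e\ge1$ and $s\in H^0(U,B_{e+1})^T$. If $\operatorname{Tr}s=0$, then $[s]=0$.*

*Proof.* By (Depth), $s$ extends to $X_I$. For any $J$, consider the bundle
$$B_J=B_{e+1}\otimes\bigotimes_{y\in J}\xi_{y,1}^{-r(p-1)}=K_{X_{I,J}}^{1-p}\otimes B_e^p.$$
It is dominant, because its level is at least $r(p-1)$. Its gaps at $x_0$ are at least $p-1$.

Apply Proposition 6.1 repeatedly, adding one general point at a time. We obtain a set $J$ satisfying (5.1) and a section $s_J\in H^0(X_{I,J},B_J)$ whose trace along the fibres is $s$.

Form $W$, $Y$ and $\theta$ as in §5. On $Y$, the section $s_J$ is a map $F_*\mathcal O_Y\to\pi^*B_e$. Its direct image on $U$ is $s:F_*\mathcal O_U\to B_e$. By adjunction, its restriction to $\pi^*F_*\mathcal O_U$ is $\pi^*s$. Thus the class
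$$[s_J]\in H^0(W,\tau^{\ge-N}\mathcal S_W\otimes B_e)^T$$
satisfies $\theta[s_J]=[s]$. Also $\operatorname{Tr}s_J=0$, since it equals $\pi^*\operatorname{Tr}s$ on the dense open set $W\cap Y$.

Since $e\ge1$, the gaps of $B_e$ at $x_0$ are at least $2$. Theorem B and Corollary 4.3(2) give
$$H^i(W,\wedge^i\mathcal T\otimes B_e)^T=0\qquad(1\le i\le N).$$
So $\operatorname{Tr}$ is injective on $H^0(W,\tau^{\ge-N}\mathcal S_W\otimes B_e)^T$. Hence $[s_J]=0$, and $[s]=0$. $\square$

**Proposition 7.2.** *For every $e\ge0$, the trace*
$$\operatorname{Tr}:H^0(U,B_{e+1})^T\to H^0(U,B_e)^T$$
*is surjective.*

*Proof.* Consider the assertion
$$(*_e)\qquad H^m(U,\wedge^i\mathcal T\otimes B_e)^T=0\quad\text{whenever } m\ge i\text{ and }m>0.$$
It holds for large $e$ by (2.1).

Assume $(*_{e+1})$, and put $\mathbb H^n=H^n(U,\mathcal S_U\otimes B_e)^T$. By (5.3), we have $\mathbb H^n=0$ for $n>0$, and the map
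$$H^0(U,B_{e+1})^T\to\mathbb H^0,\qquad s\mapsto[s],\tag{7.1}$$
is surjective. Since (5.4) degenerates, $\operatorname{Tr}:\mathbb H^0\to H^0(U,B_e)^T$ is also surjective. This gives the required surjectivity for this value of $e$.

If $e\ge1$, then Lemma 7.1 and the surjectivity of (7.1) show that $\operatorname{Tr}$ is injective on $\mathbb H^0$. In the degenerate sequence (5.4), the terms with $m>i$ vanish because $\mathbb H^{m-i}=0$. The terms with $m=i>0$ vanish because they are the graded pieces of the kernel of $\operatorname{Tr}$ on $\mathbb H^0$. So $(*_e)$ holds.

By descending induction, $(*_e)$ holds for all $e\ge1$. The proposition follows. $\square$

**Proof of Theorem A.** We first split $U$ along an arbitrary $T$-stable effective divisor $D$. Since $U$ is smooth and quasi-compact, there is an $e_0$ for which the sheaf map $F^{e_0}_*(K_U(-D))\to K_U$ is surjective. Tensor it with $\kappa^{p^e}$ and apply (2.1) to its kernel. For large $e$, this shows that
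$$H^0(U,B_{e+e_0}(-D))^T\to H^0(U,B_e)^T$$
is surjective.

Compose with the surjections of Proposition 7.2. We obtain an invariant section of $B_{e+e_0}(-D)$ with trace $1$. This is a $T$-equivariant splitting
$$\varphi:F^{e+e_0}_*\mathcal O_U(D)\to\mathcal O_U.$$

Now put $\mathcal U=\mathcal U^L_{C,\omega}$. Let $V'\subset\widetilde X_I$ be the open substack on which the underlying parabolic bundle of type $\omega$ is $\omega$-semistable. It is a $T$-torsor over a flag bundle over the $\omega$-semistable stack. The open subset $V=V'\cap U$ has complement of codimension at least two in $V'$. So the classifying map $h:V\to\mathcal U$ satisfies
$$(h_*\mathcal O_V)^T=\mathcal O_{\mathcal U}.$$
In particular, $h$ is dominant and $\mathcal U$ is normal.

Let $D_0$ be an effective Cartier divisor on $\mathcal U$, and let $D$ be the closure of $h^*D_0$ in $U$. Restrict the corresponding $\varphi$ to $V$, push it forward by $h$, and take $T$-invariants. The result is a map
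$$F^{e+e_0}_*\mathcal O_{\mathcal U}(D_0)\to\mathcal O_{\mathcal U}$$
that sends $1$ to $1$.

On a normal projective variety, every effective Weil divisor is bounded above by an effective Cartier divisor. Hence $\mathcal U$ is globally $F$-regular. $\square$

**Remark 7.3 (the fibre of the determinant).** The moduli space with varying determinant is covered by open sets $\operatorname{Spec}A^G$. Here $G$ is a projective linear group, and $\operatorname{Spec}A$ is the non-vanishing locus of an invariant section in the parameter scheme of bundles. That scheme is smooth over $\operatorname{Pic}C$.

Shrink around $L$, choose parameters $t_1,\dots,t_g$ on $\operatorname{Pic}C$ cutting out $L$, and put $A_j=A/(t_1,\dots,t_j)$. On the fixed-determinant locus, the invariant section is a section of a line bundle whose pullback $B$ to $X_I$ is dominant. Take the twist in the Quot construction so large that the omitted bundles have codimension at least three in the stack. Then (Depth) and Theorem B give
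$$H^1(G,A_g)=\varinjlim_nH^1(X_I,B^n)=0.$$

Each $H^1(G,A_j)$ is a finite $A^G$-module, by finite generation of cohomology for reductive groups [TvdK]. Its quotient by $t_{j+1}$ injects into $H^1(G,A_{j+1})$. By Nakayama's lemma, all these modules vanish near the fibre. Therefore $A^G/(t_1,\dots,t_g)=A_g^G$. So the scheme-theoretic fibre over $L$ equals the GIT quotient $\mathcal U^L_{C,\omega}$.

**Remark 7.4 (the Verlinde formula).** Let $B$ be dominant, and lift $(C,I,L)$ to the Witt ring of $k$. The projective moduli spaces exist over this ring [Yo]. The proof of Lemma 2.3 then shows that the lift of $B$ has finitely generated cohomology groups.

By Theorem B and Nakayama's lemma, its $H^1$ vanishes. So its $H^0$ is free and commutes with reduction modulo $p$. Thus $\dim H^0(X_I,B)$ equals its value in characteristic zero. That value is the dimension of the space of conformal blocks [Pa], given by the Verlinde formula.

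## References

- [Al] J. Alper, *Adequate moduli spaces and geometrically reductive group schemes*, Algebr. Geom. 1 (2014).
- [BK] M. Brion, S. Kumar, *Frobenius Splitting Methods in Geometry and Representation Theory*, Birkhäuser, 2005.
- [BMR] R. Bezrukavnikov, I. Mirković, D. Rumynin, *Localization of modules for a semisimple Lie algebra in prime characteristic*, Ann. of Math. 167 (2008).
- [CR] A. Chatzistamatiou, K. Rülling, *Higher direct images of the structure sheaf in positive characteristic*, Algebra Number Theory 5 (2011).
- [De] P. Deligne, *Cohomologie à supports propres*, SGA 4, Exposé XVII, §5.5.
- [Dem] M. Demazure, *A very simple proof of Bott's theorem*, Invent. Math. 33 (1976).
- [DI] P. Deligne, L. Illusie, *Relèvements modulo $p^2$ et décomposition du complexe de de Rham*, Invent. Math. 89 (1987).
- [Ha] N. Hara, *A characterization of rational singularities in terms of injectivity of Frobenius maps*, Amer. J. Math. 120 (1998).
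- [IY] R. Ishizuka, S. Yoshikawa, *Hodge–Tate splitting and Akizuki–Nakano vanishing in positive characteristic*, arXiv:2609.00567.
- [MR] V. B. Mehta, T. R. Ramadas, *Moduli of vector bundles, Frobenius splitting, and invariant theory*, Ann. of Math. 144 (1996).
- [MSe] V. B. Mehta, C. S. Seshadri, *Moduli of vector bundles on curves with parabolic structures*, Math. Ann. 248 (1980).
- [MSr] V. B. Mehta, V. Srinivas, *A characterization of rational singularities*, Asian J. Math. 1 (1997).
- [MY] H.-B. Moon, S.-B. Yoo, *Finite generation of the algebra of type A conformal blocks via birational geometry II: higher genus*, Proc. Lond. Math. Soc. 120 (2020).
- [Pa] C. Pauly, *Espaces de modules de fibrés paraboliques et blocs conformes*, Duke Math. J. 84 (1996).
- [Pe] A. Petrov, *Decomposition of de Rham complex for quasi-F-split varieties*, arXiv:2502.13356.
- [Sm] K. E. Smith, *Globally F-regular varieties: applications to vanishing theorems for quotients of Fano varieties*, Michigan Math. J. 48 (2000).
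- [Su] X. Sun, *Degeneration of moduli spaces and generalized theta functions*, J. Algebraic Geom. 9 (2000).
- [SZ1] X. Sun, M. Zhou, *Globally F-regular type of moduli spaces*, arXiv:2001.11640.
- [SZ2] X. Sun, M. Zhou, *Frobenius splitting of moduli spaces of parabolic bundles*, arXiv:2305.09135.
- [Te] C. Teleman, *Borel–Weil–Bott theory on the moduli stack of G-bundles over a curve*, Invent. Math. 134 (1998).
- [TvdK] A. Touzé, W. van der Kallen, *Bifunctor cohomology and cohomological finite generation for reductive groups*, Duke Math. J. 151 (2010).
- [WW] J. Wang, X. Wen, *On the moduli spaces of parabolic symplectic/orthogonal bundles on curves*, arXiv:2101.02383.
- [Yo] K. Yokogawa, *Compactification of moduli of parabolic sheaves and moduli of parabolic Higgs sheaves*, J. Math. Kyoto Univ. 33 (1993).
- [ZZ] Y. Zhang, M. Zhou, *Moduli spaces and the algebra of conformal blocks*, arXiv:2603.17517.
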